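# Termination of flips for threefolds over arbitrary fields of characteristic p ≥ 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sequence of flips of a log canonical threefold pair over a field of characteristic $p\ge5$ terminates. The field may be imperfect and the boundary may have real coefficients. No scaling, pseudo-effectivity or $\mathbb Q$-factoriality is assumed.

## 1. Introduction

Let $k$ be a field and $T$ a quasi-projective $k$-scheme, for example $\operatorname{Spec}k$. A *flip over $T$* of a pair $(X,B)$ is a diagram $X\to\bar X\leftarrow X^+$ of small birational $T$-morphisms between normal varieties projective over $T$, such that:

- $X\to\bar X$ is not an isomorphism;
- $-(K_X+B)$ and $K_{X^+}+B^+$ are $\mathbb R$-Cartier and ample over $\bar X$, where $B^+$ is the strict transform of $B$.

**Theorem 1.** *Let $k$ be any field of characteristic $p\ge5$. Let $(X,B)$ be a three-dimensional log canonical pair with $\mathbb R$-boundary, projective over $T$. Then there is no infinite sequence of flips over $T$ starting from $(X,B)$.*

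Over a perfect field all steps of the minimal model program (MMP) are known to exist [HW]. So every MMP for a $\mathbb Q$-factorial dlt threefold pair ends with a minimal model or a Mori fibre space, whichever extremal rays are chosen.

The hypothesis $p\ge5$ enters only through the existence statement (A) in §2. In characteristics 2 and 3 our proof gives Theorem 1 conditionally on (A).

### Previous results

In characteristic zero, termination for threefolds is due to Kawamata [Ka] and Shokurov [Sh2]. Their proofs use the classification of terminal singularities. A recent preprint [OAI] proves termination for projective lc fourfolds with rational boundary in characteristic zero.

For threefolds in positive and mixed characteristic, the best previous results were the following.

- The MMP *with scaling* terminates over perfect fields with $p\ge5$ (Birkar–Waldron [BW], Hacon–Witaszek [HW]). For lc pairs and $p>5$, *some* MMP terminates (Hashizume–Nakamura–Tanaka [HNT]).
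- Every sequence of flips terminates when $K_X+B$ is *pseudo-effective*, for projective lc pairs over perfect fields with $p\ge5$ (Xu [Xu, Theorem 4.5], following Waldron [Wa, Theorem 1.6]).
- Over a *positive-dimensional base* with residue characteristics $0$ or $>5$, every dlt MMP terminates in the pseudo-effective case [BMP+]. Stigant [St] removed pseudo-effectivity, working in mixed characteristic.

To my knowledge, Theorem 1 was open even for projective $\mathbb Q$-factorial klt pairs over algebraically closed fields of large characteristic.

### Method

The proof begins like the argument of [St, §3]. There one passes to a terminal model and uses Shokurov's difficulty [Sh1], a count of divisors of small discrepancy. The count drops at a flip because of the blow-up of the flipped curve. In [St] this confines the flips to the preimage of a divisor on the base. Over a field there is no such divisor, so the count must control every flip.

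We use a weighted count, corrected for the "echoes" of Alexeev–Hacon–Kawamata [AHK]. The problem is to bound it from below while the coefficients on the terminal models keep decreasing. The same problem is solved over $\mathbb C$ in [OAI], using mixed Hodge theory and the decomposition theorem. Our outline parallels theirs: we also count branches of exceptional divisors, lift line bundles from fibres, and use small modifications of étale neighbourhoods.

Two ingredients replace Hodge theory. One is a description of numerical equivalence in the fibres of a resolution in characteristic $p$ (§3). The other is an elementary negativity identity for normal crossing divisors (§4).

## 2. Preliminaries

We follow [KM, Ko], except that $a(F,X,B)$ denotes the **log** discrepancy. Divisors over $X$ are identified with their valuations. One-cycles have rational coefficients, and intersection numbers are taken over $k$ unless stated otherwise.

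A *log resolution* $(V,D)$ of $(X,B)$ consists of a regular variety $V$, projective and birational over $X$, and a reduced simple normal crossing (snc) divisor $D$. We require $D$ to contain all exceptional divisors and the strict transform of $\operatorname{Supp}B$. Strata are regular but need not be smooth over $k$. Log resolutions exist in dimension three [CP, KW]. A *double curve* is an irreducible component of the intersection of two components of $D$.

We use the following known results.

**(A) Birational MMP.** Let $(Y,\Delta)$ be a $\mathbb Q$-factorial dlt threefold pair with $\mathbb Q$-boundary, projective and birational over a normal quasi-projective variety $X$. Then negative extremal rays over $X$ can be contracted, their flips exist, and some MMP over $X$ terminates. See [BMP+, §9] for $p>5$. For $p=5$ see [HW, Theorems 1.1–1.4] over perfect fields and [XX, Theorems 1.2–1.5] in general.

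**(B) The reduced boundary.** Let $(Y,\Delta)$ be a $\mathbb Q$-factorial dlt threefold pair with $\mathbb R$-boundary, projective over $T$. The normalisation of each component of $\lfloor\Delta\rfloor$ is a universal homeomorphism [BMP+, Lemma 2.28]. In any sequence of extremal flips, the flipping and flipped loci are eventually disjoint from $\lfloor\Delta\rfloor$ (special termination: [Fu], [BMP+, Theorem 9.7]).

**(C) Monotonicity.** Log discrepancies do not decrease under a flip. They increase strictly for divisors whose centre on $X^+$ lies in the exceptional locus of $X^+\to\bar X$ [KM, Lemma 3.38].

The morphism $X^+\to\bar X$ is never an isomorphism, since otherwise $K_X+B$ would be a pullback from $\bar X$. So every threefold flip has a flipped curve.

**(D) Standard facts** ([Ko], [KM, 2.62–2.63]). The exceptional curves of a resolution of a normal surface have negative definite intersection matrix. Numerically klt surface singularities are rational. Terminal pairs are regular in codimension two. A projective birational morphism onto a $\mathbb Q$-factorial variety has an effective exceptional divisor that is relatively anti-ample, so its exceptional locus has pure codimension one.

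### Echoes

Let $E$ be a prime divisor and $Z\subset E$ a curve on a threefold. Suppose that $E$ and the threefold are regular at the generic point of $Z$. Let $e_1(E,Z)$ be the divisor obtained by blowing up $Z$ generically. Let $e_{m+1}(E,Z)$ be obtained by blowing up the intersection of $e_m(E,Z)$ with the strict transform of $E$.

Equivalently, $e_m(E,Z)$ is the monomial valuation of weights $(m,1)$ in regular parameters $(x_1,x_2)$ with $E=(x_1=0)$. These divisors are called *echoes* [AHK].

A log resolution $(V,D)$ of a klt pair is *separated* if the components of $D$ with log discrepancy $<1$ are pairwise disjoint. Such resolutions exist, by blowing up strata [KM, Proposition 2.36].

**Lemma 2.1.** *Let $(V,D)$ be a separated log resolution of a klt threefold pair, with log discrepancy function $a$. Every divisor exceptional over $V$ with $a<2$ is an echo $e_m(E,Z)$ with $a(E)<1$. For such $E$,*
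$$a(e_m(E,Z))=\begin{cases}m\,a(E)+a(F)&\text{if $Z$ lies in a second component $F$ of $D$,}\\ m\,a(E)+1&\text{otherwise.}\end{cases}$$
*In particular, every divisor with $a\le1$ appears on $V$.*

*Proof.* Let $v$ be exceptional over $V$ with $a(v)<2$, and let its centre have codimension $c\ge2$. If the centre lies in no $E$ with $a(E)<1$, then $a(v)\ge c$, which is impossible. So it lies in exactly one such $E$.

Choose regular parameters $x_1,\dots,x_c$ at the centre with $E=(x_1=0)$. Then
$$a(v)\ \ge\ a\Big(v,V,\sum_j\operatorname{div}x_j\Big)+a(E)\,v(x_1)+\sum_{j\ge2}v(x_j).$$
The first term is a nonnegative integer. Hence it is zero, $c=2$, and $v(x_2)=1$. An lc place of an snc pair is monomial, so $v$ is an echo. The formula follows from the definition. Its value exceeds $1$ because $a(F)\ge1$. ∎

### Terminal models

**Lemma 2.2.** *Every quasi-projective klt threefold pair $(X,B)$ has a terminal model: a projective birational morphism $Y_0\to X$, with $Y_0$ $\mathbb Q$-factorial, that extracts exactly the exceptional divisors with $a\le1$.*

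*Proof.* Take a separated log resolution $V$ with crepant boundary $\Delta^+-\Delta^-$, where $\Delta^\pm\ge0$ have no common component. If $B$ is rational, run a $(K_V+\Delta^+)$-MMP over $X$. By the negativity lemma it contracts exactly the components of $\Delta^-$.

In general, consider boundaries $B'$ with the same support as $B$. Require that $K_X+B'$ be $\mathbb R$-Cartier, and that $a(F,X,B')=1$ for every component $F$ of $D$ with $a(F,X,B)=1$. These are rational affine conditions, so some rational $B'$ close to $B$ satisfies them. By Lemma 2.1, $B'$ and $B$ have the same divisors with $a\le1$. ∎

The crepant boundary on $Y_0$ is effective and the resulting pair is terminal. So $Y_0$ itself has isolated terminal singularities.

**Lemma 2.3.** *There is a proper small birational morphism $Y\to Y_0$ from a normal algebraic space with isolated terminal singularities, such that $\mathcal O^h_{Y,y}$ is $\mathbb Q$-factorial for every closed point $y$.*

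*Proof.* Suppose $Y_j$ has been constructed and $\mathcal O^h_{Y_j,y}$ is not $\mathbb Q$-factorial. Choose a connected affine étale neighbourhood $(U,u)$ of $y$ that is not $\mathbb Q$-factorial. We may assume that $\kappa(u)=\kappa(y)$, that $u$ is the only point over $y$, and that $U\setminus\{u\}$ is regular.

Lemma 2.2 gives a small $\mathbb Q$-factorialisation $U'\to U$. It is an isomorphism exactly over $U\setminus\{u\}$. By étale descent, $U'$ and $Y_j\setminus\{y\}$ glue to an algebraic space $Y_{j+1}$, proper and small over $Y_j$. It is again terminal.

Each step increases the number of curves contracted by $Y_j\to Y_0$. Blowing up these curves gives distinct divisors $F$ with $a(F,Y_0,0)=2$, centred at singular points of $Y_0$.

There are only finitely many such $F$. Indeed, take a log resolution of $Y_0$ on which the preimage of the singular locus is a divisor. Its components have log discrepancy $>1$. So a divisor that is exceptional over this resolution and centred in that preimage has log discrepancy $>2$. Hence the process stops. ∎

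We call $Y$ a *locally $\mathbb Q$-factorial terminal model* of $(X,B)$. Local computations on $Y$ are made in étale neighbourhoods with trivial residue field extension. Every closed point has such a neighbourhood that is an affine $\mathbb Q$-factorial terminal threefold.

## 3. Curves in the fibres of a resolution

**Proposition 3.1.** *Let $U$ be a quasi-projective $\mathbb Q$-factorial terminal threefold, $g:V\to U$ a log resolution, and $y\in U$ a closed point. Put $S=g^{-1}(y)_{\rm red}$ and $V^h=V\times_U\operatorname{Spec}\mathcal O^h_{U,y}$.*

*Let $\gamma$ be a one-cycle on $S$ of degree zero against every line bundle on $V^h$. Then $\gamma=\sum\gamma_F$, where $F$ runs over the two-dimensional components of $S$ and each $\gamma_F$ is numerically trivial on the regular surface $F$.*

*Proof.* Let $\kappa=\kappa(y)$ and fix a prime $\ell\ne p$. For a proper $\kappa$-scheme $S'$ write $H^j(S')=H^j_{\text{ét}}(S'_{\bar\kappa},\mathbb Q_\ell)$.

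**Step 1. The map $H^2(S)\to H^2(S^\nu)$ to the normalisation is injective.** We follow the fibre through an MMP, in the spirit of [GNT].

For $\dim S'\le2$, let $\mathcal K(S')\subset H^2(S')$ consist of the classes that vanish on a resolution of each irreducible component. Pullback on $H^2$ is injective for point blow-ups of regular surfaces and for finite surjections of curves. This has three consequences.

- $\mathcal K(S')$ does not depend on the resolutions, and is zero if $\dim S'\le1$.
- A class in $\mathcal K(S')$ restricts into $\mathcal K(S'')$ for every closed $S''\subset S'$.
- Let $\pi:S''\to S'$ be surjective, and suppose each component with two-dimensional image maps birationally onto that image. Then $\beta\in\mathcal K(S')$ if and only if $\pi^*\beta\in\mathcal K(S'')$.

Also, a proper curve with $H^1(\mathcal O)=0$ has trivial $\operatorname{Pic}^0$, and hence trivial $\ell$-adic $H^1$.

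Run an MMP over $U$ for $V$ with its reduced exceptional divisor as boundary. It passes through dlt pairs $(V_j,D_j)$. It contracts every exceptional divisor, so it ends at the $\mathbb Q$-factorial variety $U$. Let $S_j$ be the fibre of $V_j$ over $y$. We prove $\mathcal K(S_j)=0$ by descending induction.

Let $\pi:V_j\to\bar V$ be the extremal contraction, and $\bar S$ the fibre of $\bar V$ over $y$. For a component $P$ of $D_j$, apply adjunction to $P+(1-\epsilon)(D_j-P)$ with $0<\epsilon\ll1$. This gives a klt pair $(P^\nu,\Theta)$ with $-(K_{P^\nu}+\Theta)$ ample over $\bar V$. By (B), $P^\nu\to P$ does not change étale cohomology.

*We claim $\mathcal K(\bar S)=0$.* If $\pi$ is divisorial, this is the induction hypothesis. Otherwise let $\pi^+:V_{j+1}\to\bar V$ be the flip. By (D), some component $P^+$ of $D_{j+1}$ is negative on the flipped ray, and so contains all flipped curves. Let $P\subset V_j$ and $\bar P\subset\bar V$ be its transforms.

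The pushforward of $(P^\nu,\Theta)$ to $\bar P^\nu$ is numerically klt, so $\bar P^\nu$ has rational singularities. The fibres of $(P^+)^\nu\to\bar P^\nu$ therefore have $H^1(\mathcal O)=0$. By (B), $R^1\pi^+_*\mathbb Q_\ell=0$. Since $\pi^+$ has geometrically connected fibres, $H^2(\bar S)\to H^2(S_{j+1})$ is injective. The claim follows.

*We claim $R^1\pi_*\mathbb Q_\ell$ has finite support.* This needs proof only when a divisor $P$ is contracted to a curve. The generic fibre of $P^\nu$ over that curve has anti-ample canonical divisor, so it has $H^1(\mathcal O)=0$.

*We claim every closed fibre of $S_j\to\bar S$ has $\mathcal K=0$.* This needs proof only when the fibre is a divisor $P$. Then $P^\nu$ has rational singularities, so $H^2(P)=H^2(P^\nu)$ injects into $H^2$ of a resolution.

Now let $\beta\in\mathcal K(S_j)$. Its image in $H^0(\bar S,R^2\pi_*\mathbb Q_\ell)$ is zero, and $H^1(\bar S,R^1\pi_*\mathbb Q_\ell)=0$. By the Leray spectral sequence, $\beta=\pi^*\bar\beta$ for some $\bar\beta$. Then $\bar\beta\in\mathcal K(\bar S)=0$. This completes the induction. Since $S^\nu$ is regular, Step 1 follows.

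**Step 2. Gluing line bundles.** Let $\lambda$ be a $\mathbb Q$-linear functional on one-cycles of $S$ that kills the numerically trivial cycles of each $F$. We show that a positive multiple of $\lambda$ is the degree function of a line bundle on $S$.

Let $C\subset S$ and $C'\subset S^\nu$ be the conductor subschemes. They have dimension at most one. After scaling $\lambda$, there are line bundles $L$ on $S^\nu$ and $L_C$ on $C$ whose degrees are given by $\lambda$. On the surfaces this uses the nondegeneracy of the intersection form modulo numerical equivalence. The difference of the pullbacks of $L$ and $L_C$ to $C'$ has degree zero on every curve, so it lies in $\operatorname{Pic}^0(C'_{\bar\kappa})$.

By Step 1 and the Mayer–Vietoris sequence, $H^1(S^\nu)\oplus H^1(C)\to H^1(C')$ is surjective. Up to a Tate twist, $H^1$ is the rational Tate module of $\operatorname{Pic}^0$. So the cokernel of
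$$\operatorname{Pic}^0(S^\nu_{\bar\kappa})\times\operatorname{Pic}^0(C_{\bar\kappa})\longrightarrow\operatorname{Pic}^0(C'_{\bar\kappa})$$
is a connected commutative algebraic group with zero Tate module. It is unipotent, and hence killed by a power of $p$.

We may therefore take powers of $L$ and $L_C$, pass to a finite extension $\kappa'/\kappa$, and twist by elements of $\operatorname{Pic}^0$, so that the two bundles become isomorphic on $C'_{\kappa'}$. By Milnor patching along the conductor square they glue to a line bundle on $S_{\kappa'}$. Its norm to $S$ is the required bundle.

**Step 3. A power of any line bundle on $S$ extends to $V^h$.** Let $\mathfrak m$ be the maximal ideal of $\mathcal O^h_{U,y}$. Put $I=\mathfrak m\mathcal O_{V^h}$, let $S_{(n)}$ be the subscheme defined by $I^n$, and put $N_n=H^2(V^h,I^n)$.

Fibres over non-closed points have dimension at most one, so each $N_n$ has finite length. The module $\bigoplus N_n$ is finitely generated over $\bigoplus\mathfrak m^n$ [EGA III, 3.3.2]. Hence one power $\mathfrak m^c$ kills every $N_n$. Moreover, for $n\gg0$ the natural map $N_{n+c}\to N_n$ has image $\mathfrak m^cN_n=0$.

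Let $n\gg0$ and let $L$ be a line bundle on $S_{(n+c)}$. The obstruction to extending $L$ to $S_{(n+c+1)}$ lies in $H^2(I^{n+c}/I^{n+c+1})$. This group is a quotient of $N_{n+c}$, because coherent $H^3$ vanishes on $V^h$. So the obstruction maps to zero in $H^2(I^n/I^{n+c+1})$. Its image there is the obstruction to extending $L|_{S_{(n)}}$ to $S_{(n+c+1)}$.

Thus some line bundle on $S_{(n+c+1)}$ agrees with $L$ on $S_{(n)}$. Iterating gives a formal line bundle extending $L|_{S_{(n)}}$. Grothendieck's existence theorem and Artin approximation [Ar, Theorem 3.5] then give a line bundle on $V^h$ with the same restriction to $S$.

Finally, a power of the absolute Frobenius of $S_{(n+c)}$ factors through $S$. So a $p$-power of any line bundle on $S$ extends to $S_{(n+c)}$. This proves Step 3.

By Steps 2 and 3, $\lambda(\gamma)=0$ for every $\lambda$ as in Step 2. The proposition follows by linear algebra. ∎

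**Proposition 3.2.** *Let $Y$ be as in Lemma 2.3. Let $g:V\to Y$ be a proper birational morphism from a regular quasi-projective variety, with snc exceptional divisor. Let $\gamma$ be a cycle of proper curves on $V$ such that $g_*\gamma=0$ and $F\cdot\gamma=0$ for every $g$-exceptional prime divisor $F$.*

*Then $\gamma=\sum\gamma_F$, summed over these $F$, where $\gamma_F$ is a cycle of proper curves in $F\cap g^{-1}(g(\operatorname{Supp}\gamma))$ and $(\gamma_F^2)_F=0$.*

*Proof.* The exceptional locus of $g$ is divisorial by (D). It contains $\operatorname{Supp}\gamma$, because a curve not contained in it is the only curve dominating its image.

Let $\Gamma$ be a curve in $g(\operatorname{Supp}\gamma)$. It is proper, and $Y$ is regular at its generic point. Over that point $g$ is a sequence of point blow-ups of a regular surface. The fibre is thus a connected union of projective lines over finite extensions of $k(\Gamma)$, one for each $F$ with $g(F)=\Gamma$.

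On this fibre $\gamma$ induces a zero-cycle of total degree zero. By connectedness it is a sum of zero-cycles of degree zero on the individual lines, and each of these is $\mathbb Q$-principal. Subtract from $\gamma$ the corresponding $\mathbb Q$-principal divisors on the proper surfaces $F$, and do this for every $\Gamma$.

This changes no intersection numbers. We are left with a finite sum $\sum_y\gamma_y$, where $\gamma_y$ is supported in the fibre over a closed point $y\in g(\operatorname{Supp}\gamma)$.

Fix $y$. The exceptional prime divisors of $V^h\to\operatorname{Spec}\mathcal O^h_{Y,y}$ are of two kinds.

1. Divisors $F$ with $g(F)=y$. These satisfy $F\cdot\gamma_y=F\cdot\gamma=0$.
2. Components $F_t$ of the base change of a divisor $F$ with $\dim g(F)=1$. If $F\to\Gamma_F$ is the Stein factorisation, they are indexed by the points $t\in\Gamma_F$ over $y$.

Let $f_t$ be the fibre of $F\to\Gamma_F$ over $t$. By flatness, degrees on $f_t$ are a fixed positive multiple of degrees on the generic fibre of $F_t$. Hence divisors of the first kind have degree zero on $f_t$. Also, the matrix $(F_t\cdot f_{t'})$, indexed by all divisors of the second kind, is invertible. This follows from negative definiteness over the codimension two points of $\operatorname{Spec}\mathcal O^h_{Y,y}$.

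So there are $q_t\in\mathbb Q$ such that $\gamma_y-\sum q_tf_t$ has degree zero against every exceptional divisor of $V^h$. Since $\mathcal O^h_{Y,y}$ is $\mathbb Q$-factorial, these divisors span $\operatorname{Pic}(V^h)_{\mathbb Q}$. By Proposition 3.1, $\gamma_y-\sum q_tf_t$ is a sum of numerically trivial cycles on divisors of the first kind.

Collect the terms on each $F$. If $g(F)$ is a point, $\gamma_F$ is numerically trivial. Otherwise $\gamma_F$ is a combination of fibres of $F\to\Gamma_F$, plus possibly a $\mathbb Q$-principal divisor when $F$ is proper. In both cases $\gamma_F^2=0$. ∎

## 4. A negativity identity

**Lemma 4.1.** *Let $G=\sum\mu_FF$ be a divisor with snc support on a regular threefold $V$, with all $\mu_F>0$. For each $F$ let $\alpha_F$ be a cycle of proper curves on $F$. Suppose that every curve $Z$ occurring in some $\alpha_F$ satisfies $G\cdot Z<0$, and that $\sum\alpha_F=0$ as a cycle on $V$. Then either all $\alpha_F$ are zero, or*
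$$\sum_F\frac{(\alpha_F^2)_F}{\mu_F}<0.$$

*Proof.* Since the cycles sum to zero, only double curves occur. A double curve $Z\subset F\cap F'$ has opposite coefficients $\pm c_Z$ in $\alpha_F$ and $\alpha_{F'}$.

We have $(Z^2)_F=F'\cdot Z$ and $(Z^2)_{F'}=F\cdot Z$. So the self-intersections of $Z$ contribute
$$c_Z^2\,\frac{(\mu_FF+\mu_{F'}F')\cdot Z}{\mu_F\mu_{F'}}=\frac{c_Z^2}{\mu_F\mu_{F'}}\Big(G\cdot Z-\sum_{q\in Z}\mu_{F''(q)}\deg q\Big).$$
Here $q$ runs over the triple points on $Z$, and $F''(q)$ is the third component through $q$.

Fix a triple point $q\in F_1\cap F_2\cap F_3$, with double curves $Z_{12},Z_{23},Z_{31}$ through it. Let $x,y,z$ be their coefficients in $\alpha_{F_1},\alpha_{F_2},\alpha_{F_3}$ respectively. The terms above that involve $q$, together with the cross terms at $q$, add up to $\deg q$ times
$$-\frac{\mu_3x^2}{\mu_1\mu_2}-\frac{\mu_1y^2}{\mu_2\mu_3}-\frac{\mu_2z^2}{\mu_3\mu_1}-\frac{2xz}{\mu_1}-\frac{2xy}{\mu_2}-\frac{2yz}{\mu_3}=-\frac{(\mu_3x+\mu_1y+\mu_2z)^2}{\mu_1\mu_2\mu_3}.$$
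Therefore
$$\sum_F\frac{\alpha_F^2}{\mu_F}=\sum_Z\frac{c_Z^2\,(G\cdot Z)}{\mu_F\mu_{F'}}-\sum_q\deg q\,\frac{(\mu_3x+\mu_1y+\mu_2z)^2}{\mu_1\mu_2\mu_3}.$$
This is negative if some $c_Z\neq0$. ∎

## 5. Termination for klt pairs

Suppose that $(X_0,B_0)\dashrightarrow(X_1,B_1)\dashrightarrow\cdots$ is an infinite sequence of klt threefold flips over $T$. Write $a_i(F)=a(F,X_i,B_i)$. A divisor is called *exceptional* if it is exceptional over $X_i$, a condition independent of $i$.

By Lemma 2.1, only finitely many exceptional divisors have $a_0\le1$. By Lemma 2.1 and (C), there is $\epsilon>0$ with $a_i\ge\epsilon$ for all $i$.

### 5.1. The weights

**Lemma 5.1.** *There is a finite set $\mathcal A$, independent of $i$, with the following property. If $F$ is exceptional, $a_i(F)\le1$, and the centre of $F$ on $X_i$ is a curve, then $a_i(F)\in\mathcal A$.*

*Proof.* Localise a terminal model of $(X_i,B_i)$ over the generic point of that curve. We obtain a regular surface with crepant boundary $B'+\sum b_jC_j$. Here $B'$ is the strict transform of $B_i$, the $C_j$ are the exceptional curves, and $0\le b_j\le1-\epsilon$. The number of $C_j$ is bounded independently of $i$, and $F$ is one of them.

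Take degrees on $C_l$ over the field $H^0(\mathcal O_{C_l})$. Put $d_l=-\deg(C_l|_{C_l})$, $d_{jl}=\deg(C_j|_{C_l})$ and $\beta_l=\deg(B'|_{C_l})$. Adjunction gives
$$(1-b_l)d_l+\sum_{j\ne l}b_jd_{jl}+\beta_l=2-2h^1(\mathcal O_{C_l}).$$
The left side is positive, so both sides equal $2$.

Thus $d_l\le2/\epsilon$. The number $\beta_l\le2$ is a nonnegative integral combination of the coefficients of $B_0$. By negative definiteness $d_{jl}d_{lj}<d_jd_l$, and the integers $d_{jl},d_{lj}$ are both zero or both positive. So only finitely many linear systems for the $b_j$ occur. Each has a unique solution. ∎

Let $J$ consist of the nonzero coefficients of $B_0$ and the positive numbers $1-a$ with $a\in\mathcal A$. Let $\Lambda\subset[0,1)$ be the finite set of nonnegative integral combinations of $J$ that are less than $1$. It contains $0$. Define
$$\nu(x)=\#\{t\in\Lambda:t<x\},\qquad \varphi(x)=2^{\nu(x)}-1.$$
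The function $\varphi:\mathbb R\to\mathbb Z_{\ge0}$ is nondecreasing and vanishes exactly for $x\le0$. It satisfies
$$\varphi(x)>\varphi(t)\qquad\text{if }t\in\Lambda,\ x>t,\tag{1}$$
$$\varphi(b+x)\ge\varphi(b)+\varphi(x)\qquad\text{if }b\in J,\ x\ge0,\ b+x<1.\tag{2}$$

To prove (2), assume $x>0$. Since $b\in\Lambda$, we have $\nu(b+x)\ge\nu(b)+1$. The elements $0$ and $b+t$, for $t\in\Lambda$ with $t<x$, show that $\nu(b+x)\ge\nu(x)+1$. These two inequalities imply (2).

Give each exceptional divisor the weight
$$w_i(F)=\varphi(2-a_i(F)).$$
It is nonincreasing in $i$.

After discarding finitely many flips and renumbering, we may assume the following.

- **(a)** The finite set $\mathcal E=\{E:a_i(E)<1\}$ is independent of $i$. It includes the components of $B_i$.
- **(b)** For $E\in\mathcal E$ and $m\ge1$, the integer $\varphi(1-m\,a_i(E))$ is independent of $i$.
- **(c)** No divisor with $a_{i+1}\le1$ has a flipped curve as its centre on $X_{i+1}$.

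Conditions (a) and (b) follow from monotonicity, since only $m<1/\epsilon$ matters. If $F$ violates (c), then $a_i(F)<a_{i+1}(F)\in\mathcal A$. This happens finitely often for each of the finitely many possible $F$.

For $E\in\mathcal E$ put
$$n(E)=\sum_{m\ge1}\varphi(1-m\,a_i(E)).$$

Let $\Gamma\subset X_{i+1}$ be a flipped curve. By (c), $X_{i+1}$ is regular at its generic point. The divisor $F$ obtained by blowing up $\Gamma$ has $2-a_{i+1}(F)=\operatorname{mult}_\Gamma B_{i+1}$. By (c) this number is less than $1$, so it lies in $\Lambda$. Then (C) and (1) give $w_i(F)>w_{i+1}(F)$. Summing over the first $i$ flips,
$$\delta_i:=\sum_{F\text{ exceptional}}\big(w_0(F)-w_i(F)\big)\ \ge\ i.\tag{3}$$
We will bound $\delta_i$ independently of $i$.

### 5.2. A common resolution

Fix a separated log resolution $W$ of $(X_0,B_0)$. For $E\in\mathcal E$, fix a regular projective compactification $\bar E_W$ of the corresponding surface $E_W\subset W$. Let $\rho$ denote the Picard number, and put
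$$c_0=\sum_{F\subset W\text{ exceptional}}w_0(F)+\sum_{E\in\mathcal E}n(E)\,\rho(\bar E_W).$$

Now fix $i$, and let $Y$ be a locally $\mathbb Q$-factorial terminal model of $(X_i,B_i)$. Choose a common log resolution $(V,D)$ of $(X_0,B_0)$ and $(X_i,B_i)$ such that:

- $V$ dominates $W$, and there is a morphism $g:V\to Y$;
- there is an effective divisor $G$ with support $D$ and with $-G$ ample over $X_i$.

To construct it, use Chow's lemma and resolution to find a regular $V_1$, projective over $X_i$, dominating $W$ and $Y$. It is the blow-up of an ideal on $X_i$, so it carries an effective divisor $H$ that is anti-ample over $X_i$. Let $h:V\to V_1$ be a log resolution of the union of $H$, the exceptional divisors and the members of $\mathcal E$. Let $D$ be the union of their strict transforms and the $h$-exceptional divisors. By (D) there is an effective, $h$-exceptional, $h$-anti-ample divisor $H'$. Take $G=s'(s\,h^*H+H')+D$ with $s'\gg s\gg0$.

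By (a), $(V,D)$ is separated for both pairs. From now on we regard each $E\in\mathcal E$ as a surface in $V$.

Call an echo $e_m(E,Z)$ on $V$, with $E\in\mathcal E$, *ordinary* if $Z$ is not a double curve. Let $\mathcal L$ consist of the exceptional components of $D$ and the echoes $e_m(E,Z)$ with $E\in\mathcal E$ and $Z$ a double curve.

By Lemma 2.1 and (b), ordinary echoes satisfy $w_0=w_i$. All other exceptional divisors outside $\mathcal L$ satisfy $w_0=w_i=0$. Hence
$$\delta_i=M_0-M_i,\qquad\text{where }M_j=\sum_{F\in\mathcal L}w_j(F)<\infty\quad(j=0,i).\tag{4}$$

For $E\in\mathcal E$, let $R_E$ be the space of $\mathbb Q$-divisors on $E$ that are supported on double curves and have degree zero on every proper double curve in $E$. Put $r(E)=\dim R_E$.

### 5.3. The upper bound

**Lemma 5.2.** $M_0\le c_0+\sum_{E\in\mathcal E}n(E)\,r(E)$.

*Proof.* Let $\mathcal Z_E$ be the finite set of curves on $E_W$ whose strict transforms on $E$ are double curves. By (D), the exceptional locus of $V\to W$ is a union of components of $D$, none of them in $\mathcal E$. So $V\to W$ is an isomorphism over the generic point of any curve $Z\subset E_W$ outside $\mathcal Z_E$. The echoes of such a curve are ordinary.

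Apply Lemma 2.1 on $W$. A member of $\mathcal L$ with $w_0>0$ is either a divisor on $W$, or an echo $e_m(E_W,Z)$ with $Z\in\mathcal Z_E$. In the second case its weight is at most $\varphi(1-m\,a_0(E))$. Thus
$$M_0\le\sum_{F\subset W\text{ exceptional}}w_0(F)+\sum_En(E)\,|\mathcal Z_E|.$$

Consider the combinations of curves in $\mathcal Z_E$ whose closures are numerically trivial on $\bar E_W$. They form a space of dimension at least $|\mathcal Z_E|-\rho(\bar E_W)$. Pullback embeds this space in $R_E$, because the exceptional curves of $E\to E_W$ are double curves. So $|\mathcal Z_E|\le r(E)+\rho(\bar E_W)$, and the lemma follows. ∎

### 5.4. The lower bound

Write $b_E=1-a_i(E)$. Split $\mathcal E=\mathcal P\sqcup\mathcal C$, where $\mathcal P$ consists of the divisors whose centre on $X_i$ is a closed point. By Lemma 5.1, $b_E\in J$ for $E\in\mathcal C$, so (2) applies to these coefficients. For $\mathcal P$ we use the following lemma instead.

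**Lemma 5.3.** *The pushforward $g_*:\bigoplus_{E\in\mathcal P}R_E\to Z_1(Y)_{\mathbb Q}$ to one-cycles on $Y$ is injective.*

*Proof.* Let $(\alpha_E)$ lie in the kernel and put $\gamma=\sum\alpha_E$. Each $E\in\mathcal P$ is proper and is not $g$-exceptional. If $F$ is $g$-exceptional, then $F|_E$ is a sum of double curves, so $F\cdot\gamma=0$.

Proposition 3.2 gives $\gamma=\sum\gamma_F$ with $\gamma_F^2=0$. Put $\alpha_F=-\gamma_F$ for $g$-exceptional $F$. Put $\alpha_F=0$ for the components of $D$ that are neither $g$-exceptional nor in $\mathcal P$.

The cycles $\alpha_F$, over all components of $D$, sum to zero. Each has square zero; for $E\in\mathcal P$ this follows from the definition of $R_E$. Every curve involved is contracted in $X_i$, and so is $G$-negative. By Lemma 4.1 all these cycles vanish. ∎

**Lemma 5.4.** $M_i\ge\sum_{E\in\mathcal E}n(E)\,r(E)$.

*Proof.* A *branch* of $E\in\mathcal E$ is a double curve in $E$ that is not contracted by $g$. The curves in $E$ contracted by $g$ are proper and have negative definite intersection matrix. So an element of $R_E$ is determined by its coefficients on the branches, and
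$$E\text{ has at least }r(E)\text{ branches.}\tag{5}$$

Let $\mathcal G$ be the finite set of curves on $Y$ that are images of branches. We claim that every divisor with $w_i>0$ whose centre on $Y$ is a curve $\Gamma\in\mathcal G$ belongs to $\mathcal L$. Otherwise it is an ordinary echo $e_m(E,Z)$. Then $Z$ lies in no $g$-exceptional divisor, so $g$ is an isomorphism over the generic point of $g(Z)=\Gamma$. This is impossible, because a double curve also dominates $\Gamma$.

It therefore suffices to find distinct divisors, with centres in $\mathcal G$, of total weight at least $\sum n(E)r(E)$.

The crepant boundary on $Y$ is $\sum b_EE_Y$, where $E_Y=g(E)$. The space $Y$ is regular at the generic point of each $\Gamma\in\mathcal G$. Let $F_\Gamma$ be the divisor obtained by blowing up $\Gamma$. Since the pair is terminal,
$$2-a_i(F_\Gamma)=\sum_Eb_E\operatorname{mult}_\Gamma E_Y<1.\tag{6}$$
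Let $s(E,\Gamma)$ be the number of branches of $E$ over $\Gamma$. Over the generic point of $\Gamma$, the map $E\to E_Y$ is the normalisation. Hence $s(E,\Gamma)\le\operatorname{mult}_\Gamma E_Y$.

*First blow-ups.* By (6) and repeated use of (2),
$$w_i(F_\Gamma)\ \ge\ \sum_{E\in\mathcal C}s(E,\Gamma)\,\varphi(b_E)+\theta_\Gamma,$$
where
$$\theta_\Gamma=\max\{\varphi(b_E):E\in\mathcal P,\ s(E,\Gamma)>0\}$$
and the maximum of the empty set is $0$.

For an integer $t\ge1$, let $\mathcal P_t=\{E\in\mathcal P:\varphi(b_E)\ge t\}$. The image of $\bigoplus_{E\in\mathcal P_t}R_E$ under $g_*$ is supported on the curves $\Gamma$ with $\theta_\Gamma\ge t$. By Lemma 5.3 there are at least $\sum_{E\in\mathcal P_t}r(E)$ such curves. Summing over $t$ gives
$$\sum_\Gamma\theta_\Gamma\ge\sum_{E\in\mathcal P}\varphi(b_E)\,r(E).$$
Together with (5) for $E\in\mathcal C$, this yields
$$\sum_{\Gamma\in\mathcal G}w_i(F_\Gamma)\ \ge\ \sum_{E\in\mathcal E}\varphi(1-a_i(E))\,r(E).\tag{7}$$

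*Higher echoes.* The terms of $n(E)$ with $m\ge2$ vanish unless $b_E>1/2$. Suppose $b_E>1/2$, and let $\Gamma$ be the image of a branch of $E$. By (6), $\operatorname{mult}_\Gamma E_Y=1$, and no other branch with coefficient $>1/2$ lies over $\Gamma$.

The echoes $e_m(E_Y,\Gamma)$ are therefore defined. The rest of the boundary on $Y$ is effective, so their log discrepancies are at most $1+m\,a_i(E)$. As $E$, the branch and $m\ge2$ vary, these divisors are distinct from one another and from all $F_\Gamma$. By (5) their total weight is at least
$$\sum_{E\in\mathcal E}r(E)\sum_{m\ge2}\varphi(1-m\,a_i(E)).$$
Adding this to (7) proves the lemma. ∎

By (3), (4) and Lemmas 5.2 and 5.4,
$$i\ \le\ \delta_i=M_0-M_i\ \le\ c_0$$
for every $i$. The constant $c_0$ does not depend on $i$, so this is a contradiction. Theorem 1 holds for klt pairs.

## 6. Log canonical pairs

The remaining reduction is standard.

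First consider a sequence of extremal flips of a $\mathbb Q$-factorial dlt pair $(Y,\Delta)$ over $T$. By (B), the flipping and flipped loci are eventually disjoint from $\lfloor\Delta\rfloor$. From then on they are flips of the klt pair with boundary $\Delta-\lfloor\Delta\rfloor$, so the sequence is finite by §5. Divisorial contractions lower $\rho(Y/T)$. Hence every sequence of birational MMP steps for such a pair is finite.

Over a birational base these steps exist even when $\Delta$ is real. Indeed, a negative extremal ray is also negative for a nearby klt $\mathbb Q$-boundary, so (A) applies.

Now suppose $(X_i,B_i)$ is an infinite sequence of lc flips $X_i\to\bar X_i\leftarrow X_{i+1}$. On a log resolution of $(X_0,B_0)$, take as boundary the strict transform of $B_0$ plus the reduced exceptional divisor. Run an MMP over $X_0$. By the negativity lemma, the result is a crepant $\mathbb Q$-factorial dlt model $(Y_0,\Delta_0)\to(X_0,B_0)$.

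Given such a model $(Y_i,\Delta_i)$ of $(X_i,B_i)$, run an MMP over $\bar X_i$ and call its output $(Y_{i+1},\Delta_{i+1})$. It has at least one step, because $K_{Y_i}+\Delta_i$ is not nef over $\bar X_i$.

On a common resolution, the pullback of $K_{Y_i}+\Delta_i$ has two expressions:

- the pullback of $K_{Y_{i+1}}+\Delta_{i+1}$ plus an effective divisor exceptional over $Y_{i+1}$;
- the pullback of $K_{X_{i+1}}+B_{i+1}$ plus an effective divisor exceptional over $X_{i+1}$.

The pullbacks in these two expressions are nef over $\bar X_i$, so they are equal by the negativity lemma. Since $K_{X_{i+1}}+B_{i+1}$ is ample over $\bar X_i$, the map $Y_{i+1}\dashrightarrow X_{i+1}$ is a crepant morphism, and the construction continues.

Concatenating these programs gives an infinite MMP over $T$ for a $\mathbb Q$-factorial dlt pair. We have just shown that this is impossible. Theorem 1 is proved. ∎
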